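\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ei}{\mathrm{ei}}
\newcommand{\es}{\mathrm{es}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\overline{m}}
\newcommand{\oS}{\overline{S}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\allowdisplaybreaks

\title{A phase transition for the maximum of\\ branching random walk in random environment}
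\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For branching random walk on $\Z$ with bounded i.i.d.\ branching rates, the position of the maximum $M_t$ has been determined beyond first order only under a condition $v_0>v_c$ on its speed. We locate $M_t$ up to an error $t^{2/3+o(1)}$ for every law of the environment and deduce that this condition marks a phase transition. The central limit theorem holds if and only if $v_0\ge v_c$. If $v_0<v_c$, which happens already for two-valued environments, then $M_t$ lags at least $ct/\log^2t$ behind $v_0t$, and the F-KPP front becomes almost linearly wide along a sequence of times. For finitely valued environments in this phase, the fluctuations of $M_t$ and its distance to the front of the parabolic Anderson model are both of order $t/\log^3t$, instead of $\sqrt t$ and $O(\log t)$. We identify their joint limit laws.
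\end{abstract}

\section{Introduction, model and main results}

The basic question about branching random walk in a spatial random environment is how disorder changes Bramson's description \cite{Br} of the rightmost particle. The maximum has a deterministic speed $v_0$, see \cite{GF,CP}. Given the environment it is concentrated: tightness was proved along subsequences in \cite{K1}, under the annealed law in \cite{K2}, and for almost every environment in \cite{CDa}, following \cite{CDO}. This leaves the question of where it is concentrated. \v{C}ern\'y and Drewitz \cite{CD} showed that the quenched median has Gaussian fluctuations and lies within $O(\log t)$ of the first moment prediction. They assume that $v_0$ exceeds a critical speed $v_c$, and leave open whether this always holds. The same assumption is made in \cite{K2} and, in continuous space, in \cite{DS}, where potentials violating it are also constructed. As far as we know, no correction to the linear growth has been identified when it fails. In this paper we treat all laws of the environment, and we find that the case $v_0<v_c$ is a different phase.

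The model is that of \cite{CD,K1}. Under $\PP$, with expectation $\EE$, let $(\xi(x))_{x\in\Z}$ be i.i.d., with essential infimum and supremum satisfying $0<\ei<\es<\infty$. Particles perform continuous-time simple random walks of rate one, and a particle at $x$ is replaced by two at rate $\xi(x)$, all independently. The quenched law with one initial particle at $x$ is $P_x^\xi$, and $P=\PP\otimes P_0^\xi$ is the annealed law. The path of a particle and its ancestors is its genealogy. Let $M_t$ be the rightmost position at time $t$ and $m(t)$ its median under $P_0^\xi$. Let $\om(t)$ be the largest $x$ for which the $P_0^\xi$-expected number of particles in $[x,\infty)$ at time $t$ is at least $1/2$. This is the front of the parabolic Anderson model. Finally, let $w(t,x)$ be the $P_x^\xi$-probability that some particle has a negative position at time $t$. By \cite[Proposition 7.1]{CD} it solves the F-KPP equation
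\[
\partial_tw=\Delta w+\xi w(1-w),\qquad w(0,x)=\mathbf 1_{\{x<0\}},
\]
where $\Delta f(x)=\frac12(f(x+1)+f(x-1))-f(x)$.

For a finite interval $I\subset\Z$ let $\cH_I$ be the Anderson Hamiltonian $\Delta+\xi$ on $I$ with zero boundary condition. Its eigenvalues $\lambda_{I,j}$, $1\le j\le|I|$, lie in $[\ei-2,\es)$. We write $\lambda_I$ for the largest one and set $\lambda_n:=\lambda_{[0,n]}$. The empirical law of the eigenvalues of $\cH_{[0,n]}$ converges a.s.\ to a deterministic measure $\nu$, the density of states \cite{CL}. Put
\[
\gamma(\theta):=\int\log(2|\theta-\lambda|)\,\nu(d\lambda),\qquad
F(\lambda):=\max_{\theta\ge\lambda\vee\ei}\frac{\gamma(\theta)}{\theta}.
\]
By the Thouless formula $\gamma$ is the Lyapunov exponent of the Anderson model. The two speeds are
\[
\frac1{v_0}=F(\es),\qquad \frac1{v_c}=\gamma'(\es)=\int\frac{\nu(d\lambda)}{\es-\lambda};
\]
Remark \ref{rem:CD} compares this with the notation of \cite{CD}. The first identity is the formula of G\"artner and Freidlin \cite{GF}. Define
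\[
S(n):=\sum_{z=0}^{n-1}F(\lambda_z),\qquad \oS(n):=nF(\lambda_n),
\]
and extend $S$ to $[0,\infty)$ by linear interpolation. Its slopes lie in $[1/v_0,F(\ei)]$.

Our first result says that the G\"artner--Freidlin formula gives the local speed at $z$, once the top of the spectrum is replaced by the best eigenvalue met before $z$.

\begin{theorem}\label{th:Main}
For every law of the environment, $P$-a.s.\ as $t\to\infty$,
\[
M_t=S^{-1}(t)+O(t^{2/3}\log^3t)\qquad\text{and}\qquad m(t)=S^{-1}(t)+O(t^{2/3}\log^3t).
\]
\end{theorem}

The second result describes the two phases.

\begin{theorem}\label{th:Phase}
\begin{enumerate}[(a)]
\item If $v_0\ge v_c$, then under $P$ the process $((M_{ut}-v_0ut)/\sqrt t)_{u\ge0}$ converges in law to a non-degenerate Brownian motion.
\item If $v_0<v_c$, then the following hold.
\begin{enumerate}[(i)]
\item $P$-a.s., $\liminf_{t\to\infty}(v_0t-M_t)\,t^{-1}\log^2t>0$.
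\item There is no deterministic $a_t$ with $(M_t-a_t)\,t^{-1}\log^3t\to0$ in $P$-probability.
\item $\PP$-a.s., $\limsup_{t\to\infty}(\om(t)-m(t))\,t^{-1}\log^3t>0$.
\item There is $c>0$ such that $\PP$-a.s.\ one can find $t_i\to\infty$ and $0<x_i<y_i$ with
\[
w(t_i,x_i)\to0,\qquad w(t_i,y_i)\to1,\qquad y_i-x_i\ge\frac{c\,t_i}{\log^3t_i\,\log\log t_i}.
\]
\end{enumerate}
\item If $\es\ge2\,\ei$, there is $p_0=p_0(\ei,\es)>0$ such that $\PP[\xi(0)\ne\ei]\le p_0$ implies $v_0<v_c$.
\end{enumerate}
\end{theorem}

The scales $t/\log^2t$ and $t/\log^3t$ are the true ones when $\es$ is an isolated point of the support of $\xi(0)$, for instance when $\xi(0)$ takes finitely many values. In that case let $p:=\PP[\xi(0)=\es]$. Let $X$ be a rate one simple random walk, started at $x$ under $\bP_x$, with hitting times $H_y$, and write
\[
e_\theta(s):=\exp\int_0^s(\xi(X_{s'})-\theta)\,ds'.
\]
Let $A,A'$ be independent, each with the law of $1/(1-\bE_0[e_{\es}(H_1)])$ given $\xi(0)<\es$. These variables are bounded. For $\phi\in[0,1]$ take a Poisson process on $(0,\infty)\times\R$ with intensity $du\otimes\mu_\phi$, where
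\[
\mu_\phi:=(1-p)^2\sum_{j\in\Z}p^{\,j-\phi}\,\mathrm{Law}(j-\phi-1+A+A').
\]
Let $Z(u)$ be the height of its highest point in $(0,u]\times\R$.

\begin{theorem}\label{th:Limit}
Assume that $v_0<v_c$ and that $\es$ is isolated in the support of $\xi(0)$. Set
\[
r_t:=\frac{\log(v_0t)}{\log(1/p)},\qquad K:=\frac{\pi^2v_0}{\es}\Big(1-\frac{v_0}{v_c}\Big),\qquad a_t:=v_0t-\frac{Kt}{2r_t^2}.
\]
Let $t\to\infty$ in such a way that the fractional part of $r_t$ tends to $\phi$. Then under $P$, in the sense of finite-dimensional distributions in $u>0$,
\[
\frac{r_t^3}{Kt}\big(M_{ut}-ua_t,\ \om(ut)-ua_t\big)\ \longrightarrow\ \Big(\int_0^uZ(s)\,ds,\ uZ(u)\Big).
\]
In particular $r_t^3(\om(t)-M_t)/(Kt)$ converges in law to $\int_0^1(Z(1)-Z(s))\,ds$, which is a.s.\ positive.
\end{theorem}

\begin{remark}
For $v_0>v_c$, Theorem \ref{th:Phase}(a) is \cite[Theorem 2.1]{CD}; only the critical case is new. Part (c) shows that the assumption of \cite{CD} can fail in their model, and (b) shows that their central limit theorem and their logarithmic bound then fail too. By the proof of Lemma \ref{lem:gamma}, $v_0-v_c$ has the sign of $\es-v_c\gamma(\es)$. Adding a constant to $\xi$ changes neither $v_c$ nor $\gamma(\es)$, so it moves any example from (c) through the critical point. Part (b)(iv) gives a negative answer to the lattice version of open question (ii) in \cite{CDS}, which asks whether the width of the front is $O(\log t)$. In random media only logarithmic growth was known \cite{CDS}. Linear and power-law growth were known for specially constructed deterministic media \cite{HN,DHH}; see also \cite{LXZZ} for almost periodic ones.
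\end{remark}

To explain the results we recall the first moment argument. Tilting the walk by $e_\theta$, $\theta\ge\es$, shows that no particle reaches $n$ much before time $n\gamma(\theta)/\theta$, and the best choice of $\theta$ gives $n/v_0$. If the optimum is interior, then the tilted walk has speed $v_0$, and a population following it neither grows nor decays exponentially. If $v_0<v_c$, then even the slowest tilted walk is too fast, and such a population decays. The loss must be made up by resting on islands of high potential, where the growth rate is a principal eigenvalue. An actual population has to do this in advance, so on the way past $z$ it can only count on the rate $\lambda_z$. This leads to $S$. An expectation may fall below one and recover later on the best island of $[0,n]$, which leads to $\oS$.

That a single favourable region can set the speed of a front is known from \cite{LS,NRRZ}. That a branching walk differs from its expectation because it can only use islands it has reached was found in \cite{OR} for Pareto potentials. Here the potential is bounded, and the islands are the Lifshitz states at the edge of the spectrum.

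Subsections 2.1 and 2.2 develop tilts with $\theta$ inside the spectrum of the infinite-volume operator. Subsection 2.3 excludes early arrivals by a barrier argument with a tilt that increases along the path, a device borrowed from time-inhomogeneous models \cite{FZ,Ma}. Subsection 2.4 builds a matching strategy which rests at record islands. It turns a first moment bound into a probability bound through the Feynman--Kac formula for the F-KPP equation, in the spirit of \cite{Br}. In subsection 2.5 a telescoping argument shows that islands left of the origin do not help, which proves Theorem \ref{th:Main}. Sections 3 and 4 prove Theorems \ref{th:Phase} and \ref{th:Limit}.

\section{Details}

Constants $c,C>0$ depend only on the law of $\xi(0)$ and may change from line to line.

\subsection{On the spectrum of $\cH_I$}

The eigenvalue $\lambda_I$ increases with $I$. Let $\cN_I(\mu)$ be the number of eigenvalues of $\cH_I$ above $\mu$. Changing one value $\xi(x)$ is a rank one perturbation, and removing one bond is a perturbation with one positive and one negative eigenvalue. Each changes $\cN_I$ by at most one. In particular,
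\begin{equation}\label{eq:cut}
|\cN_{I\cup J}-\cN_I-\cN_J|\le1\qquad\text{for adjacent intervals }I,J.
\end{equation}
We use Le Page's theorem \cite{LP}, see also \cite[Theorem A.1]{CKM}: for a bounded non-constant i.i.d.\ potential there is $\alpha>0$ such that
\begin{equation}\label{eq:LP}
\nu([\lambda,\lambda+\eps])\le C\eps^\alpha\qquad\text{for all }\lambda\in\R,\ \eps>0.
\end{equation}
The next lemma contains standard forms of IMS localization and of the Lifshitz tail bound.

\begin{lemma}\label{lem:loc}
\begin{enumerate}[(a)]
\item For every integer $l\ge1$, every interval $I$ has a subinterval $J$ with $|J|\le l$ and $\lambda_J\ge\lambda_I-5/l^2$.
\item Let $\eta>0$ satisfy $\PP[\xi(0)\le\es-\eta]\ge\eta$. With constants depending only on $\eta$,
\[
\EE[\cN_I(\es-\eps)]\le C|I|e^{-c/\sqrt\eps},\qquad \nu((\es-\eps,\es])\le Ce^{-c/\sqrt\eps}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
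(a) Let $\chi$ be the $\ell^2$-normalized function proportional to $\sin(\pi x/(l+1))\mathbf 1_{[1,l]}(x)$, let $\chi_z$ be its translates, and let $\varphi\ge0$ be the normalized principal eigenfunction of $\cH_I$. Then $\sum_z\|\chi_z\varphi\|^2=1$ and
\[
\sum_z\langle\chi_z\varphi,\cH_I\chi_z\varphi\rangle=\lambda_I-\Big(1-\cos\frac\pi{l+1}\Big)\sum_x\varphi(x)\varphi(x+1)\ge\lambda_I-\frac5{l^2}.
\]
So some $\chi_z\varphi$ has Rayleigh quotient at least $\lambda_I-5/l^2$.

(b) Cut $\Z$ into tiles of $l$ sites, and call a tile bad if $\xi>\es-\eta$ on all of it. For any tile $J$ and $y\in J$,
\[
\sum_{x\in J}\varphi(x)^2\le2l\varphi(y)^2+2l^2\sum_{x,x+1\in J}(\varphi(x+1)-\varphi(x))^2.
\]
Hence every $\varphi$ supported in $I$ and vanishing on the bad tiles satisfies
\[
\langle\varphi,(\es-\cH_I)\varphi\rangle=\tfrac12\sum_x(\varphi(x+1)-\varphi(x))^2+\sum_x(\es-\xi(x))\varphi(x)^2\ge cl^{-2}\|\varphi\|^2.
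\]
By the min-max principle, $\cN_I(\es-cl^{-2})$ is at most the number of sites of $I$ in bad tiles. This number has mean at most $|I|(1-\eta)^l$.
\end{proof}

Let $\vartheta(\lambda)$ be the largest maximizer in the definition of $F(\lambda)$.

\begin{lemma}\label{lem:gamma}
On $(-\infty,\es+1]$ the function $F$ is positive, bounded, non-increasing and H\"older continuous. The maximizer $\theta_*$ in $F(\es)$ is unique, $\vartheta$ is non-decreasing, and $\vartheta(\lambda)\to\theta_*$ as $\lambda\to\es$. If $v_0\ge v_c$, then $\gamma'(\theta_*)=1/v_0$. If $v_0<v_c$, then for $\eps\ge0$
\begin{equation}\label{eq:Taylor}
F(\es-\eps)=\frac1{v_0}+\beta\eps+O(\eps^2),\qquad\beta:=\frac1\es\Big(\frac1{v_0}-\frac1{v_c}\Big)>0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma_\delta(\theta):=\int\log(2(|\theta-\lambda|\vee\delta))\,\nu(d\lambda)$. This function is $1/\delta$-Lipschitz, and by \eqref{eq:LP}
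\begin{equation}\label{eq:gdelta}
0\le\gamma_\delta(\theta)-\gamma(\theta)=\int_0^\delta\nu((\theta-\eps,\theta+\eps))\frac{d\eps}\eps\le C\delta^\alpha.
\end{equation}
So $\gamma$ is H\"older continuous. Since also $\gamma(\theta)\sim\log\theta$ at infinity, the claims on $F$ follow. If $\lambda<\lambda'$, then either $\vartheta(\lambda)\ge\lambda'$ and $\vartheta(\lambda')=\vartheta(\lambda)$, or $\vartheta(\lambda)<\lambda'\le\vartheta(\lambda')$. Thus $\vartheta$ is non-decreasing.

By Lemma \ref{lem:loc}(b), all negative powers of $\es-\lambda$ are $\nu$-integrable. On $[\es,\infty)$ the function $\gamma$ is strictly concave, so $\theta\gamma'(\theta)-\gamma(\theta)$ is strictly decreasing. Hence $\theta_*$ is unique, and $\vartheta(\lambda)\to\theta_*$ by compactness. If $\es\,\gamma'(\es)\ge\gamma(\es)$, then $\theta\gamma'-\gamma$ vanishes at $\theta_*$, and $1/v_0=\gamma'(\theta_*)\le1/v_c$. Otherwise $\theta_*=\es$ and $1/v_0=\gamma(\es)/\es>1/v_c$.

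For \eqref{eq:Taylor} it suffices to show that $\gamma(\es-\eps)=\gamma(\es)-\eps/v_c+O(\eps^2)$. The error is the $\nu$-integral of
\[
\log|\es-\eps-\lambda|-\log(\es-\lambda)+\frac\eps{\es-\lambda}.
\]
For $\lambda\le\es-2\eps$ this is at most $\eps^2/(\es-\lambda)^2$ in modulus. The remaining set has mass at most $Ce^{-c/\sqrt\eps}$, and the integrand is bounded in $L^2(\nu)$ by \eqref{eq:LP} and Lemma \ref{lem:loc}(b). The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For $\theta>\lambda_I$ define
\[
\Gamma_I(\theta):=\log\det(2(\theta-\cH_I))=\sum_j\log(2(\theta-\lambda_{I,j})),\qquad\Gamma_\emptyset:=0.
\]
From now on $N$ is a large integer, and
\[
\ell:=\lceil N^{2/3}\rceil,\qquad h:=N^{2/3}\log^3N,\qquad\delta:=N^{-\kappa}.
\]
The constant $\kappa$ is so large that $\delta^\alpha\le N^{-2}$ and $F(\lambda)-F(\lambda+\delta)\le N^{-2}$ for $\lambda\le\es$. A record of a sequence is an index whose term strictly exceeds all earlier terms.

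\begin{lemma}\label{lem:good}
$\PP$-a.s., for all large $N$, the following hold uniformly over intervals $I,J\subset[-N^2,N^2]$.
\begin{enumerate}[(a)]
\item For every continuous $g$ of total variation $V$ on $[\ei-2,\es]$,
\[
\Big|\sum_jg(\lambda_{I,j})-|I|\int g\,d\nu\Big|\le CV\sqrt{|I|\log N}.
\]
\item If $\theta>\lambda_I$, then $\Gamma_I(\theta)\le|I|\gamma(\theta)+\sqrt{|I|}\log^2N$. If $\theta\ge\lambda_I+\delta$, then also $\Gamma_I(\theta)\ge|I|\gamma(\theta)-\sqrt{|I|}\log^2N$. If $I,J$ are adjacent and $\theta\ge\lambda_{I\cup J}+\delta$, then $|\Gamma_{I\cup J}(\theta)-\Gamma_I(\theta)-\Gamma_J(\theta)|\le C\log N$.
\item $\lambda_I\le\es-c/\log^2N$, and $\lambda_I\ge\es-o(1)$ if $|I|\ge\ell$.
\item For $|x|\le N$, the sequence $(\lambda_{x+[(k-1)\ell,(k+1)\ell)})_{1\le k\le N}$ has at most $\log^2N$ records.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Concatenating translates of $I$ and using \eqref{eq:cut} gives $|\EE\cN_I(\mu)-|I|\nu((\mu,\infty))|\le1$. By the bounded differences inequality, $\cN_I(\mu)$ deviates from its mean by more than $3\sqrt{|I|\log N}$ with probability at most $2N^{-18}$. Take a union bound over $I$ and over the $j/|I|$-quantiles $\mu$ of $\nu$. Monotonicity and the Borel--Cantelli lemma give
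\[
\sup_\mu\big|\cN_I(\mu)-|I|\nu((\mu,\infty))\big|\le C\sqrt{|I|\log N}.
\]
Now integrate by parts.

(b) The function $g(\lambda)=\log(2(|\theta-\lambda|\vee\delta))$ has variation at most $C\log N$, uniformly in $\theta$. Apply (a) and \eqref{eq:gdelta} for the first two claims, and \eqref{eq:cut} for the third.

(c) The upper bound follows from Lemma \ref{lem:loc}(b) and Borel--Cantelli. Given $\eps>0$, a stretch of a certain fixed length on which $\xi>\es-\eps/2$ has principal eigenvalue above $\es-\eps$. An interval of length $\ell$ contains no such stretch with probability at most $e^{-c(\eps)\ell}$, which gives the lower bound.

(d) A record is also a record of the subsequence of the same parity, which is i.i.d. With ties broken at random, the record indicators of an i.i.d.\ sequence are independent with means $1,\frac12,\frac13,\dots$. So the number $R$ of records of either parity satisfies $\EE e^R\le N^C$. Markov's inequality and Borel--Cantelli conclude.
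\end{proof}

In particular $\lambda_n\to\es$ a.s. Whenever $N$ appears below, we fix $\xi$ and take $N$ so large that the conclusions of Lemma \ref{lem:good} hold.

\subsection{On crossings of an interval}

By the many-to-one formula, the $P_x^\xi$-expected number of particles whose genealogy hits $y$ along a path in a set $B$, counted at the hitting time, is $\bE_x[e_0(H_y);B]$. We evaluate such expressions by a weighted form of the classical description of passage times of birth and death chains \cite{KM}.

\begin{lemma}\label{lem:cross}
Let $I=[x,y)$, $\theta>\lambda_I\vee0$ and $x\le z\le y$. Then
\begin{equation}\label{eq:det}
\bE_z[e_\theta(H_y);H_y<H_{x-1}]=\exp\big(\Gamma_{[x,z)}(\theta)-\Gamma_I(\theta)\big).
\end{equation}
Let $Q_I^\theta$ have density $e^{\Gamma_I(\theta)}e_\theta(H_y)\mathbf 1_{\{H_y<H_{x-1}\}}$ with respect to $\bP_x$. Under $Q_I^\theta$ the time $H_z$ is a sum of independent exponential variables, with mean $\Gamma'_{[x,z)}(\theta)$ and variance $-\Gamma''_{[x,z)}(\theta)$. With $s:=\Gamma_I'(\theta)$, and for every event $B\subset\{H_y\ge s\}$,
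\begin{equation}\label{eq:local}
Q_I^\theta\big[H_y\in[s,s+1]\big]\ge\frac c{1+s},\qquad
\bE_x[e_0(H_y);H_y<H_{x-1},B]\ge e^{\theta s-\Gamma_I(\theta)}Q_I^\theta[B].
\end{equation}
\end{lemma}

\begin{proof}
For $z<y$ the left side of \eqref{eq:det} is $\frac12\int_0^\infty e^{t(\cH_I-\theta)}(z,y-1)\,dt$. This is the $(z,y-1)$ entry of the inverse of $2(\theta-\cH_I)$, a tridiagonal matrix with off-diagonal entries $-1$. Cramer's rule gives \eqref{eq:det}.

By the strong Markov property $H_z$ has the same law under $Q_I^\theta$ as under $Q_{[x,z)}^\theta$. By \eqref{eq:det} its Laplace transform at $v\ge0$ is
\[
\prod_j\frac{\theta-\lambda_{[x,z),j}}{\theta+v-\lambda_{[x,z),j}},
\]
which identifies its law. In particular $H_y$ has a log-concave density, with mean $s$ and standard deviation at most $s$. A log-concave density on $\R$ with mean $0$ and variance $1$ is bounded below on $[0,1/9]$ by an absolute constant \cite[Theorem 5.14]{LV}. This gives the first bound in \eqref{eq:local}. The second holds since $e_0(H_y)=e^{\theta H_y}e_\theta(H_y)$.
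\end{proof}

Let $T_y$ be the first time at which some particle is at $y$. The next two subsections prove the following estimate. Its uniformity in the starting point is needed for the F-KPP equation.

\begin{proposition}\label{prop:main}
$\PP$-a.s., for all large $N$ and all $-N\le x<y\le N$,
\begin{gather}
P_x^\xi\Big[T_y\le\min_{L\ge0}\Big\{\frac{3L}{2v_0}+\sum_{z=x}^{y-1}F(\lambda_{[x-L,z]})\Big\}-h\Big]\le e^{-N^c},\label{eq:early}\\
P_x^\xi[M_t<y]\le e^{-N^c}\qquad\text{for every }t\ge\sum_{z=x}^{y-1}F(\lambda_{[x,z]})+Ch.\label{eq:late}
\end{gather}
\end{proposition}

The proofs use the environment only through Lemma \ref{lem:good}, so we shift the starting point to $0$ and call the target $n$. For the same reason Lemma \ref{lem:early} holds for any starting point in $[-2N,2N]$.

\subsection{On early arrivals}

Write $S_L(n):=\sum_{z=0}^{n-1}F(\lambda_{[-L,z]})$.

\begin{lemma}\label{lem:early}
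Let $\ell\le n\le3N$ and $0\le L\le N^{3/2}$. Each of the following events has $P_0^\xi$-probability at most $e^{-c\ell}$.
\begin{enumerate}[(a)]
\item Some genealogy hits $n$ before $-L-1$, and by time $S_L(n)-h$.
\item Some genealogy hits $n$ by time $S_L(n)+3L/(2v_0)-h$, and its minimum until then is $-L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=\lceil n/\ell\rceil$ and $x_k=k\ell\wedge n$. For $0\le k<q$ put
\[
\theta_k:=\vartheta(\lambda_{[-L,x_{k+1})}+\delta),\qquad
g_k:=\Gamma_{[-L,x_{k+1})}(\theta_k)-\Gamma_{[-L,x_k)}(\theta_k),
\]
and let $t_k:=\sum_{j<k}g_j/\theta_j$ for $k\le q$. The $\theta_k$ are non-decreasing, and $\theta_k=\theta_*+o(1)$ by Lemmas \ref{lem:gamma} and \ref{lem:good}(c). By Lemma \ref{lem:good}(b),
\[
g_k/\theta_k=(x_{k+1}-x_k)F(\lambda_{[-L,x_{k+1})})+O(\sqrt\ell\log^2N).
\]
Since $z\mapsto F(\lambda_{[-L,z]})$ is monotone and bounded, it follows that $t_q=S_L(n)+O(\ell\log^2N)$. In particular $S_L(n)-h<t_q-\ell$.

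By \eqref{eq:det} and the strong Markov property, the density
\[
\mathbf 1_{\{H_n<H_{-L-1}\}}\prod_{k<q}\exp\Big(g_k+\int_{H_{x_k}}^{H_{x_{k+1}}}(\xi(X_s)-\theta_k)\,ds\Big)
\]
with respect to $\bP_0$ defines a probability measure $Q$. Let $Y_k:=H_{x_k}-t_k$. For an event $B$ determined by time $H_{x_k}$ we have $\bE_0[e_0(H_{x_k});H_{x_k}<H_{-L-1},B]=E_Q[e^{V_k};B]$, where
\[
V_k:=\sum_{j<k}\theta_j(Y_{j+1}-Y_j)=\theta_{k-1}Y_k-\sum_{j=1}^{k-1}(\theta_j-\theta_{j-1})Y_j.
\]
As the tilts are non-decreasing,
\begin{equation}\label{eq:Abel}
V_k\le\theta_{k-1}(Y_k+\ell)-\theta_0\ell\qquad\text{if }Y_j\ge-\ell\text{ for all }j<k.
\end{equation}
Apply this at the first $k$ with $Y_k<-\ell$. Except with probability $qe^{-\theta_0\ell}$, every genealogy that hits some $x_k$ before $-L-1$ has $Y_k\ge-\ell$. This proves (a), and (b) for $L=0$.

Let $L\ge1$. It remains to count the genealogies in (b) with $Y_k\ge-\ell$ for all $k$. They have $Y_q+\ell\le3L/(2v_0)$. By \eqref{eq:Abel} their expected number is at most
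\begin{equation}\label{eq:left}
\exp\Big((\theta_*+o(1))\frac{3L}{2v_0}-\theta_0\ell\Big)\,Q[H_{-L}<H_n].
\end{equation}
By \eqref{eq:det} and its mirror image, the $Q$-probability of visiting $-L$ between $H_{x_k}$ and $H_{x_{k+1}}$ is
\[
\exp\big(\Gamma_{(x_k,x_{k+1})}(\theta_k)-\Gamma_{(-L,x_{k+1})}(\theta_k)-\Gamma_{[-L,x_k)}(\theta_k)\big)
\le\exp\big(-2\gamma(\theta_k)(L+x_k)+3\sqrt{L+n}\log^2N\big).
\]
Here $\gamma(\theta_k)=\theta_*/v_0+o(1)$ and $\sqrt{L+n}\log^2N=o(L+\ell)$. So \eqref{eq:left} is at most $e^{-c\ell}$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:early}]
The minimum in \eqref{eq:early} is at most $S_0(n)\le Cn$, so the claim is trivial for $n<\ell$. By the many-to-one formula and a Poisson tail bound, some genealogy makes $N^{3/2}$ jumps by time $CN$ with probability at most $e^{-N}$. Now sum Lemma \ref{lem:early}(b) over $L\le N^{3/2}$.
\end{proof}

\subsection{On late arrivals}

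The next lemma takes the place of a second moment computation.

\begin{lemma}\label{lem:crit}
Let $N^{1/4}\le b\le N$, $0<n<n'\le n+C_0b$ and $\tau:\{0,\dots,n\}\to[0,C_0N]$. Assume the following.
\begin{enumerate}[(i)]
\item For $0\le x\le n$, the $P_x^\xi$-probability that some genealogy hits $n'$ before $-1$, and by time $\tau(n)-\tau(x)+3b$, is at most $1/N$.
\item $\bE_0[e_0(H_n);B]\ge e^{-b}$, where
\[
B:=\{H_n<H_{-1},\ H_n\le\tau(n)+b,\ H_x\ge\tau(x)-b\text{ for }0\le x\le n\}.
\]
\end{enumerate}
Then, for large $N$, $P_0^\xi[M_t<n]\le e^{-N^c}$ for every $t\ge\tau(n)+Cb$. Here $C$ also depends on $C_0$.
\end{lemma}

\begin{proof}
Let $\widetilde w(s,x)$ be the $P_x^\xi$-probability that some genealogy hits $n'$ before $-1$, and by time $s$. It increases in $s$ and solves $\partial_s\widetilde w=\Delta\widetilde w+\xi(1-\widetilde w)\widetilde w$ for $0\le x<n'$. Put $t_0=\tau(n)+2b$. On $B$, for $s\le H_n$, we have
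\[
t_0-s\le t_0-H_{X_s}\le\tau(n)-\tau(X_s)+3b,
\]
so $\widetilde w(t_0-s,X_s)\le1/N$ by (i). The Feynman--Kac formula and (ii) give
\begin{align*}
\widetilde w(t_0,0)&\ge\bE_0\Big[\exp\Big(\int_0^{H_n}\xi(X_s)(1-\widetilde w(t_0-s,X_s))\,ds\Big)\widetilde w(t_0-H_n,n);B\Big]\\
&\ge e^{-\es\,t_0/N}e^{-b}\,\widetilde w(b,n).
\end{align*}
A single walk makes exactly $n'-n$ jumps in time $b$, all to the right, with probability at least $e^{-Cb}$. A walk started at $n'$ is in $[n',\infty)$ at any given time with probability at least $1/2$. Hence
\begin{equation}\label{eq:weak}
P_0^\xi[M_t\ge n]\ge e^{-C_1b}\qquad\text{for all }t\ge t_0.
\end{equation}

Let $s=4C_1b/\ei$. By thinning, the process contains a branching walk with constant rate $\ei$. Its size at time $s$ is geometric with mean $e^{\ei s}$, and given its tree each position is distributed as $X_s$. By Markov's inequality, except with probability $e^{-\ei s/2}+2\bP_0[|X_s|>s^{2/3}]\le e^{-N^c}$, there are at least $\frac12e^{2C_1b}$ particles in $[-s^{2/3},s^{2/3}]$ at time $s$. Such a particle at $x$ has a descendant at $0$ at time $s+|x|$ with probability at least $e^{-Cs^{2/3}}$. Let $t\ge t_0+2s$. By \eqref{eq:weak} each of these particles has, independently, a descendant in $[n,\infty)$ at time $t$ with probability at least $e^{-3C_1b/2}$. All of them fail with probability at most $\exp(-\frac12e^{C_1b/2})$.
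\end{proof}

\begin{proof}[Proof of \eqref{eq:late}]
Increasing $n$ by less than $\ell$, we may assume $n=q\ell$. We apply Lemma \ref{lem:crit} with $\tau=S$, $b=h$ and $n'=n+\lceil4v_0h\rceil$. Since $S(n')\ge S(n)+4h$, condition (i) follows from Lemma \ref{lem:early}(a) with starting point $x$ and $L=x$. For (ii) we describe a set of paths contained in $B$.

\emph{Crossing and resting times.} Let $x_k=k\ell$, $I_k=[x_k,x_{k+1})$ and $\mu_k=\lambda_{[0,x_{k+1})}$, so that $\mu_k>\ei$. Let $\theta_k$ now denote a maximizer of $\Gamma_{I_k}(\theta)/\theta$ over $\theta\ge\mu_k+\delta$, and set
\[
\sigma_k:=\Gamma_{I_k}(\theta_k)/\theta_k,\qquad s_k:=\Gamma_{I_k}'(\theta_k),\qquad\omega_k:=\sigma_k-s_k.
\]
The derivative of $\Gamma_{I_k}(\theta)/\theta$ at $\theta_k$ is $-\omega_k/\theta_k$. So $\omega_k\ge0$, and $\omega_k=0$ unless $\theta_k=\mu_k+\delta$. Lemma \ref{lem:good}(b) gives $\sigma_k=\ell F(\mu_k)+O(\sqrt\ell\log^2N)$. Thus $s_k,\omega_k\le C\ell$, and
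\begin{equation}\label{eq:sched}
\sum_{i<k}\sigma_i=S(x_k)+O(\ell\log^2N),\qquad k\le q.
\end{equation}

\emph{Resting places.} Let $J_0=I_0$ and $J_k=I_{k-1}\cup I_k$ for $k\ge1$. Let $j(k)$ be the last record of $(\lambda_{J_j})_{0\le j\le k}$. Every subinterval of $[0,x_{k+1})$ with at most $\ell$ sites lies in some $J_j$ with $j\le k$. So Lemma \ref{lem:loc}(a) gives
\begin{equation}\label{eq:rate}
\lambda_{J_{j(k)}}\ge\mu_k-5/\ell^2.
\end{equation}
Put $R_j:=\sum_{k<q:\,j(k)=j}\omega_k$. By Lemma \ref{lem:good}(d) at most $1+\log^2N$ of the $R_j$ are non-zero.

\emph{The paths.} For $k=0,\dots,q-1$ in turn, the walk starts at $x_k$, stays in $J_k$ for time $R_k$, and is at $x_k$ at the end of this period. It then hits $x_{k+1}$ before $x_k-1$, after a further time in $[s_k,s_k+1]$. Because $j(i)\le i$, all the times $\omega_i$ with $i<k$ have been spent when $x_k$ is first hit. Hence $H_{x_k}\ge\sum_{i<k}\sigma_i$ and $H_n\le\sum_{i<q}\sigma_i+q$. By \eqref{eq:sched} these paths belong to $B$.

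\emph{Their weight.} The normalized principal eigenfunction $\varphi>0$ of $\cH_{J_k}$ satisfies $\varphi(x\pm1)\le2(1+\es)\varphi(x)$ on $J_k$, so $\varphi(x_k)\ge e^{-C\ell}$. A rest therefore contributes the factor
\[
e^{R_k\cH_{J_k}}(x_k,x_k)\ge\exp(R_k\lambda_{J_k}-C\ell).
\]
By \eqref{eq:local} the crossing of $I_k$ contributes at least $(c/\ell)e^{-\theta_k\omega_k}$. Altogether
\[
\log\bE_0[e_0(H_n);B]\ge\sum_{k<q}\omega_k(\lambda_{J_{j(k)}}-\theta_k)-C\ell\log^2N-Cq\log N.
\]
If $\omega_k>0$, then $\lambda_{J_{j(k)}}-\theta_k\ge-5/\ell^2-\delta$ by \eqref{eq:rate}. So the sum is at least $-C$, and (ii) holds.
\end{proof}

\subsection{Proof of Theorem \ref{th:Main}}

It remains to remove the minimum over $L$ from \eqref{eq:early}.

\begin{lemma}\label{lem:left}
$\PP$-a.s., $D_L:=\sum_{z\ge0}\big(F(\lambda_{[0,z]})-F(\lambda_{[-L,z]})\big)$ is finite for all $L$, and $D_L/L\to0$.
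\end{lemma}

\begin{proof}
For $i,k\ge0$ let
\[
d_k(i):=\sum_{z\ge k-i}\big(F(\lambda_{[-i,z]})-F(\lambda_{[-i-1,z]})\big).
\]
All terms are non-negative, and for fixed $k$ the sequence $(d_k(i))_{i\ge0}$ is stationary and ergodic. By stationarity of $\xi$ its mean telescopes:
\[
\EE d_k(0)=\sum_{j\ge k}\big(\EE F(\lambda_j)-\EE F(\lambda_{j+1})\big)=\EE F(\lambda_k)-1/v_0.
\]
Now $D_L=\sum_{i<L}d_i(i)\le\sum_{i<k}d_0(i)+\sum_{i<L}d_k(i)$. The ergodic theorem gives $\limsup D_L/L\le\EE F(\lambda_k)-1/v_0$, which tends to $0$ as $k\to\infty$.
\end{proof}

By Lemma \ref{lem:left}, for $x=0$ the minimum in \eqref{eq:early} is at least $S(y)-C(\xi)$, with $C(\xi)<\infty$ independent of $y$. Apply Proposition \ref{prop:main} with $N=\lceil2v_0t\rceil$. Since $S^{-1}$ is Lipschitz, we get for $\PP$-a.e.\ $\xi$ and all large $t$
\[
P_0^\xi\Big[\max_{s\le t}M_s>S^{-1}(t)+Ch\Big]+P_0^\xi\big[M_t<S^{-1}(t)-Ch\big]\le e^{-t^c}.
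\]
This proves the claim for $m(t)$. By Borel--Cantelli it also gives the upper bound on $M_t$ at all large times, and the lower bound at large integer times. Between integer times $k$ and $k+1$, follow one line of descent of a rightmost particle. It makes more than $\log^2k$ jumps with summable probability, so the lower bound extends to all large times.\qed

\section{The phase transition -- Proof of Theorem \ref{th:Phase}}

\subsection{On $\om(t)$}

\begin{proposition}\label{prop:PAM}
For every law of the environment there is $c>0$ such that $\PP$-a.s., for all large $n$ and $t$,
\begin{enumerate}[(a)]
\item $\om(t)\ge n$ if $t\ge\oS(n)+n^{2/3}$;
\item $\om(t)\le\max\{x\ge0:\oS(x)\le t+t^{1-c}\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The expected number of particles in $[x,\infty)$ at time $t$ is $\bE_0[e_0(t);X_t\ge x]$.

(a) Let $N=n$ and $I=[0,n]$. As $\Gamma_I(\theta)\to-\infty$ for $\theta\downarrow\lambda_n>\ei$, the function $\Gamma_I(\theta)/\theta$ has an interior maximizer on $(\lambda_n,\infty)$. There, by Lemma \ref{lem:good}(b),
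\[
s:=\Gamma_I'(\theta)=\Gamma_I(\theta)/\theta\le\oS(n)+C\sqrt n\log^2n.
\]
By \eqref{eq:local}, $\bE_0[e_0(H_{n+1});H_{n+1}\le s+1]\ge c/n$. The remaining time contributes a factor of at least $\frac12e^{\ei(t-s-1)}$, which proves (a).

(b) We first show that for some $c_1>0$, all $x\ge2$ and all $L\ge0$,
\begin{equation}\label{eq:leftPAM}
(x+L)F(\lambda_{[-L,x]})\ge\oS(x)-Cx^{1-c_1}-C(\xi).
\end{equation}
Let $x/2\le z\le x$. A subinterval of $[-L,x]$ with at most $x/2$ sites lies in $[-L,z]$ or in $[0,x]$. By Lemma \ref{lem:loc}(a) and H\"older continuity,
\[
F(\lambda_x)-F(\lambda_{[-L,x]})\le\big(F(\lambda_x)-F(\lambda_{[-L,z]})\big)^++Cx^{-c_1}\le F(\lambda_z)-F(\lambda_{[-L,z]})+Cx^{-c_1}.
\]
Summing over $z$ gives $\oS(x)-xF(\lambda_{[-L,x]})\le2D_L+Cx^{1-c_1}$. Lemma \ref{lem:left} now gives \eqref{eq:leftPAM}.

Fix $c<c_1\wedge\frac14$, let $x_t$ be the maximum in (b), and let $N=\lceil t\rceil$. We bound $\bE_0[e_0(t);X_t>x_t]$. Paths with more than $N^{3/2}$ jumps contribute at most $e^{-N}$. Split the others according to their range $I=[-L,x]$ up to time $t$, where $x>x_t\ge\ell$, and let $\theta=\vartheta(\lambda_I+\delta)$. Such a path first hits one endpoint of $I$, then the other, and stays in $I$ afterwards. By \eqref{eq:det}, its mirror image and Lemma \ref{lem:good}(b), the first two pieces have $e_\theta$-weight at most
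\[
2\exp\big(-(x+L)\gamma(\theta)+3\sqrt{|I|}\log^2N\big).
\]
The last piece has weight at most $\sup_{s\ge0}\|e^{s(\cH_I-\theta)}\mathbf 1\|_2\le\sqrt{|I|}$. So the range $I$ contributes at most
\[
\exp\big(\theta\,[t-(x+L)F(\lambda_I)]+CN^{3/4}\log^2N\big).
\]
We have $x\le v_0\oS(x)$ and $\oS(x)>t+t^{1-c}$. By \eqref{eq:leftPAM} the square bracket is therefore at most $-t^{1-c}/2$. The sum over $I$ tends to zero.
\end{proof}

\subsection{On the case $v_0<v_c$}

We prove part (b). By Lemma \ref{lem:good}(c) and \eqref{eq:Taylor}, a.s.\ for large $n$,
\begin{equation}\label{eq:slow}
F(\lambda_n)\ge\frac1{v_0}+\frac c{\log^2n},\qquad\text{while}\qquad F(\lambda_n)\to\frac1{v_0}.
\end{equation}
Since $\sum_{j\ge k}j^{-3}\le Ck^{-2}$, it follows that for a smaller $c$, a.s.,
\begin{equation}\label{eq:drop}
F(\lambda_{2^k})-F(\lambda_{2^{k+1}})\ge c/k^3\qquad\text{for infinitely many }k.
\end{equation}

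(i) This follows from Theorem \ref{th:Main}, the bound $S(n)\ge nF(\lambda_n)$ and \eqref{eq:slow}.

(ii) Suppose that such a centering exists. By Theorem \ref{th:Main}, $S^{-1}(t)=a_t+o(t/\log^3t)$ in probability. If $t_n$ is a median of $S(n)$, then $n$ is a median of $S^{-1}(t_n)$. As $S$ is bi-Lipschitz, $S(n)=t_n+o(n/\log^3n)$ in probability. So there are deterministic $u_k$ with
\[
U_k:=2^{-k}\big(S(2^{k+1})-S(2^k)\big)=u_k+o(k^{-3})\qquad\text{in probability}.
\]
Let $n=2^k$ and $Y_j=\lambda_{[jn/4,(j+2)n/4)}$ for $0\le j\le14$. Choose $\mu$ with $\PP[Y_0\ge\mu]\ge\frac1{24}\ge\PP[Y_0>\mu]$. Since $Y_0$ is independent of $(Y_j)_{j\ge3}$, the event $Y_0\ge\mu\ge\max_{j\ge3}Y_j$ has probability at least $1/48$. On it all $Y_j$ are at most $\lambda_n$, so $\lambda_{4n-1}\le\lambda_n+C/n^2$ by Lemma \ref{lem:loc}(a). Hence $|U_k-U_{k+1}|\le Cn^{-c}$ with probability at least $1/48$, which forces $u_k-u_{k+1}=o(k^{-3})$. As $u_k\to1/v_0$, we obtain $u_k=1/v_0+o(k^{-2})$. This contradicts \eqref{eq:slow}.

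(iii) Take $k$ as in \eqref{eq:drop} and $n=2^{k+1}$. Then $S(n)-\oS(n)\ge cn/\log^3n$. At time $t=\oS(n)+n^{2/3}$, Proposition \ref{prop:PAM}(a) gives $\om(t)\ge n$, while Theorem \ref{th:Main} gives $m(t)\le n-cn/\log^3n$.

(iv) We first find a sudden drop of $\oS$. Let $n=2^k$, $l=2^{\lceil k/2\rceil}$ and $Y_j=\lambda_{[(j-2)l,jl]}$ for $j\ge2$. By Lemma \ref{lem:loc}(a),
\[
F(\lambda_{jl})=F\big(\max_{i\le j}Y_i\big)+O(n^{-c}).
\]
Along each residue class modulo $3$ the $Y_j$ are i.i.d. As in Lemma \ref{lem:good}(d), the number $R$ of records of such a class with index in $(n/l,2n/l]$ satisfies $\EE e^R\le C$. So a.s., for large $k$, the sequence $(Y_j)$ has at most $9\log k$ records in this range. For large $k$ satisfying \eqref{eq:drop} there is thus a $j$ in this range with $F(\lambda_{(j-1)l})-F(\lambda_{jl})\ge c/(k^3\log k)$. With $y_0:=(j-1)l\in[n,2n]$ and a smaller $c$, we get
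\[
\oS(y_0+l)\le\oS(y_0)-D,\qquad D:=\frac{cn}{k^3\log k}.
\]

Let $y_*$ minimize $\oS$ over $[y_0,\infty)$. Then $y_*\le3n$ and $F(\lambda_{y_*})\le F(\lambda_{y_0})-D/y_0$. By Lemma \ref{lem:loc}(a) there is $J\subset[0,y_*]$ with $|J|\le l$ and $F(\lambda_J)\le F(\lambda_{y_*})+Cn^{-c}$. This interval cannot lie in $[0,y_0]$, so $y:=\max J>y_0$. Moreover
\begin{equation}\label{eq:fast}
\sum_{z=0}^yF(\lambda_{[z,y]})\le yF(\lambda_J)+Cl\le\oS(y_*)+o(D).
\end{equation}
Let $d=\lfloor v_0D/4\rfloor$ and $x=y_0-d$. For large $k$ we have $F(\lambda_z)\le5/(4v_0)$ for all $z\ge x$. So for every $L\ge0$
\begin{equation}\label{eq:notfast}
\frac{3L}{2v_0}+\sum_{z=0}^xF(\lambda_{[z,x+L]})\ge\oS(x+L)+\frac L{4v_0}\ge\oS(y_*)+\frac D{16}.
\end{equation}
The last step uses the minimality of $y_*$ if $L>d$, and $\oS(x+L)\ge xF(\lambda_{y_0})\ge\oS(y_0)-D/2$ if $L\le d$.

Proposition \ref{prop:main} also holds for the reflected environment. Use it with $N=3n$, target $-1$ and $t=\oS(y_*)+D/32$. By \eqref{eq:fast} and \eqref{eq:notfast} we get $w(t,y)\ge1-e^{-N^c}$ and $w(t,x)\le e^{-N^c}$. Since $y-x>d$ and $t$ is of order $n$, this proves (iv).\qed

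\subsection{On the case $v_0\ge v_c$}

We prove part (a). Now $\gamma'(\theta_*)=\gamma(\theta_*)/\theta_*=1/v_0$. No resting is needed, which allows an error below $\sqrt t$. Let $\tau(x):=\Gamma_{[0,x)}(\theta_*)/\theta_*$ and $n=N$. We write $\tO(\cdot)$ for bounds up to a fixed power of $\log N$. By Lemma \ref{lem:good}(c), $\theta_*\ge\lambda_J+c/\log^2N$ for all $J\subset[0,N^2]$. For non-empty $J=[x,y)$ in this range we claim
\begin{gather}
\tau(y)-\tau(x)=\Gamma_J(\theta_*)/\theta_*+\tO(1)=|J|/v_0+\tO(\sqrt{|J|}),\qquad\Gamma_J'(\theta_*)=|J|/v_0+\tO(\sqrt{|J|}),\label{eq:c1}\\
c|J|\le-\Gamma_J''(\theta)\le\tO(|J|)\qquad\text{for }|\theta-\theta_*|\le\log^{-3}N.\label{eq:c2}
\end{gather}
The first part of \eqref{eq:c1} is Lemma \ref{lem:good}(b). For the second apply Lemma \ref{lem:good}(a) to $g(\lambda)=1/((\theta_*-\lambda)\vee\log^{-3}N)$, whose integral is $\gamma'(\theta_*)+O(N^{-2})$ by Lemma \ref{lem:loc}(b). Finally \eqref{eq:c2} follows from $-\Gamma_J''(\theta)=\sum_j(\theta-\lambda_{J,j})^{-2}$.

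We apply Lemma \ref{lem:crit} with $b=N^{2/5}$ and $n'=n+\lceil5v_0b\rceil$. By \eqref{eq:det} and \eqref{eq:c1}, the probability in (i) is at most $\exp(\theta_*(\tau(n)+3b-\tau(n')))\le e^{-\theta_*b}$.

For (ii) cut $[0,n)$ into blocks with lengths in $[\ell,2\ell]$. Let $I=[x,y)$ be a block and $s=\tau(y)-\tau(x)$. By \eqref{eq:c1} and \eqref{eq:c2} there is $\theta=\theta_*+\tO(\ell^{-1/2})$ with $\Gamma_I'(\theta)=s$. By concavity of $\Gamma_I$,
\[
\theta s-\Gamma_I(\theta)\ge\theta_*s-\Gamma_I(\theta_*)+(\theta-\theta_*)(s-\Gamma_I'(\theta_*))\ge-\tO(1).
\]
Under $Q_I^\theta$ each $H_z$, $x\le z\le y$, has mean $\tau(z)-\tau(x)+\tO(\sqrt\ell)$ and variance $\tO(\ell)$. A sum of independent exponentials with variance $\sigma^2$ falls $v$ below its mean with probability at most $e^{-v^2/(4\sigma^2)}$. With \eqref{eq:local}, the event
\[
\{H_y\in[s,s+1],\ H_z\ge\tau(z)-\tau(x)-b\text{ for }x\le z\le y\}
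\]
therefore has $Q_I^\theta$-probability at least $c/\ell$, and $e_0$-weight at least $e^{-\tO(1)}$. Concatenating the at most $N^{1/3}$ blocks gives (ii). Thus
\begin{equation}\label{eq:c3}
P_0^\xi[M_t<n]\le e^{-n^c}\qquad\text{for }t\ge\tau(n)+Cn^{2/5}.
\end{equation}

Let $\rho_x:=\bE_x[e_{\theta_*}(H_{x+1})]$, which a.s.\ lies in $[c,1)$, and let
\[
G_n:=-\sum_{x=0}^{n-1}\log\rho_x=-\log\bE_0[e_{\theta_*}(H_n)].
\]
Splitting according to whether the walk visits $-1$ gives $e^{-\theta_*\tau(n)}\le e^{-G_n}\le e^{-\theta_*\tau(n)}+\rho_{-1}e^{-G_n}$. Hence $G_n-\theta_*\tau(n)$ is a.s.\ bounded. The many-to-one formula gives $P_0^\xi[T_n\le t]\le e^{\theta_*t-G_n}$. Combining this with \eqref{eq:c3} as in subsection 2.5, we obtain
\begin{equation}\label{eq:c4}
G_{M_t}/\theta_*=t+O(t^{2/5})\qquad P\text{-a.s.}
\end{equation}

The variables $-\log\rho_x$ are bounded and stationary, with mean $\theta_*/v_0$. Killing the walk at $-k-1$ changes $\rho_0$ by at most $\prod_{x=-k}^0(1+\theta_*-\xi(x))^{-1}$, which is exponentially small in $L^2(\PP)$. A stationary function of an i.i.d.\ sequence with summable $L^2$ errors of finite-range approximation satisfies the invariance principle, provided $\lim\Var(G_n)/n>0$; see \cite[Theorem 21.1]{Bi}. To check this condition, note that
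\[
\rho_x=\frac{1+\rho_{x-1}\rho_x}{2(1+\theta_*-\xi(x))}.
\]
So $G_n$ is the sum of $\sum_{x=0}^{n-1}\log(1+\theta_*-\xi(x))$ and another non-increasing function of $\xi$. Harris' inequality gives $\Var G_n\ge n\Var\log(1+\theta_*-\xi(0))$.

Finally, \eqref{eq:c4} reads $M_t-v_0t=-v_0(G_{M_t}/\theta_*-M_t/v_0)+O(t^{2/5})$. Since $M_t/t\to v_0$ a.s., part (a) follows by a random time change.\qed

\begin{remark}\label{rem:CD}
The comparison of $G_n$ with $\Gamma_{[0,n)}$ works for every $\theta\ge\es$, and shows that $\gamma(\theta)=-\EE\log\bE_0[e_\theta(H_1)]$. So the function $L$ of \cite{CD} is $L(\eta)=-\gamma(\es-\eta)$. Our speeds are thus the usual ones, $v_c=1/L'(0)$ and $v_0=\inf_{\eta\le0}(\eta-\es)/L(\eta)$.
\end{remark}

\subsection{Environments with $v_0<v_c$}

We prove part (c). Fix $\ei$ and $\es$, and let $\PP[\xi(0)\ne\ei]\to0$. By the rank bound of subsection 2.1, $\nu$ converges weakly to the density of states of $\Delta+\ei$. The bound of Lemma \ref{lem:loc}(b) holds uniformly, so the integrals defining $\gamma(\es)$ and $\gamma'(\es)$ converge as well. Their limits are $\mu$ and $1/\sinh\mu$, where $\cosh\mu=1+\es-\ei$. Since
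\[
\mu\sinh\mu>2(\cosh\mu-1)=2(\es-\ei)\ge\es,
\]
we eventually have $1/v_0\ge\gamma(\es)/\es>\gamma'(\es)=1/v_c$.\qed

\section{Limit laws -- Proof of Theorem \ref{th:Limit}}

Call a site high if $\xi=\es$ there, and low otherwise. There is $\eta>0$ with $\xi\le\es-\eta$ at all low sites. A run is a maximal interval of high sites. It is known that the longest run determines $\es-\lambda_n$ to first order, see \cite{BW}. We need the next order, where the surroundings of the run matter. The same effect produces the periodic amplitudes of Lifshitz tails found in \cite{NL}.

For a run $[x+1,x+R]$ let
\[
\rho=\bE_x[e_\es(H_{x+1})],\qquad\rho'=\bE_{x+R+1}[e_\es(H_{x+R})],\qquad\cL:=R-1+\frac1{1-\rho}+\frac1{1-\rho'}.
\]
We call $\cL$ the effective length of the run. The first holding time shows that $\rho,\rho'\le1/(1+\eta)$. Write $\Lambda(y):=\es-1+\cos(\pi/y)$, so that $R$ consecutive high sites have principal eigenvalue $\Lambda(R+1)$. Throughout this section $n=v_0t$ and $r=r_t$, so that $np^r=1$.

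\begin{lemma}\label{lem:run}
\begin{enumerate}[(a)]
\item There is a constant $C_2$ with the following property. If $I$ contains at most $R$ consecutive high sites, then $\lambda_I\le\Lambda(R+C_2)$. Moreover $\bE_x[e_{\Lambda(R+C_2)}(\sigma)]\le1$ for every low $x\in I$, where $\sigma$ is the exit time of $I$.
\item Let $W$ consist of a run of length $R\ge0.9r$ and a flank of $\lceil r^2\rceil$ sites on each side. If each flank contains at most $2r/3$ consecutive high sites, then $\lambda_W=\Lambda(\cL+o(1))$, uniformly as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Treat all sites outside $I$ as low, and let $k=\pi/(R+C_2)$. Set $\psi=1$ at low sites. On a run of length $R'\le R$ with midpoint $z_0$ set $\psi(z)=\cos(k(z-z_0))/\cos(k(R'+1)/2)$. This formula gives $1$ at the two neighbouring low sites, so $(\Delta+\xi)\psi=\Lambda(R+C_2)\psi$ at high sites. At a low site $x$,
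\[
\psi(x\pm1)\le1+\sin k\,\tan\frac{k(R+1)}2=1+\sin k\,\cot\frac{k(C_2-1)}2\le1+\frac2{C_2-1}.
\]
Hence $(\Delta+\xi)\psi(x)\le\es-\eta+2/(C_2-1)\le\Lambda(R+C_2)$ if $C_2$ is large. So $\psi$ is a positive supersolution on $I$, which gives the first claim. The second follows by stopping the supermartingale $e_{\Lambda(R+C_2)}(s)\psi(X_s)$ at $\sigma$.

(b) By (a), $\lambda_W=\Lambda(y)$ with $R+1\le y\le R+C_2$. Let $\eps=\es-\lambda_W=O(r^{-2})$. For large $r$ we have $\Lambda(2r/3+C_2)\le\es-\frac32\eps$. Let the run be $[x+1,x+R]$, let $\varphi>0$ be the principal eigenfunction of $\cH_W$, and let $B$ be the event that $X$ hits $x+1$ before leaving $W$. As $\lambda_W$ exceeds the principal eigenvalue of the left flank,
\[
\widehat\rho:=\varphi(x)/\varphi(x+1)=\bE_x[e_\es(H_{x+1})e^{\eps H_{x+1}};B].
\]
Use H\"older's inequality with exponents $3/2$ and $3$, the bound $e_\es\le1$, and (a) for the left flank. They show that the event $\{H_{x+1}>r\}$ contributes at most $\bP_0[H_1>r]^{1/3}=o(1)$. Off this event $e^{\eps H_{x+1}}=1+o(1)$, and $\bP_x[B^c]\le r^{-2}$. Thus $\widehat\rho=\rho+o(1)$.

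On $[x,x+R+1]$ the function $\varphi$ is a multiple of $\sin(k(z-z_1))$, with $k=\pi/y$ and consecutive zeros $z_1<x$ and $z_1+y>x+R+1$. With $a=x+1-z_1$ we have $\widehat\rho=\cos k-\sin k\cot(ka)$. Since $k\to0$ and $\rho\le1/(1+\eta)$, this gives $a=1/(1-\rho)+o(1)$. In the same way $z_1+y-(x+R)=1/(1-\rho')+o(1)$. Adding the two gives $y=\cL+o(1)$.
\end{proof}

Define the non-decreasing process $Z_n$ by
\begin{equation}\label{eq:Zn}
F(\lambda_{\lfloor un\rfloor})=\frac1{v_0}+\frac{\pi^2\beta}{2r^2}-\frac{\pi^2\beta}{r^3}Z_n(u),\qquad u\ge0.
\end{equation}
Note that $\mu_\phi((z,\infty))$ is of order $p^z$. Hence $Z$ is a.s.\ constant near any fixed $u>0$, $Z(0+)=-\infty$, and $\EE|Z(u)|\le C(1+|\log u|)$.

\begin{lemma}\label{lem:Z}
The finite-dimensional distributions of $(Z_n(u),\int_0^uZ_n(s)\,ds)_{u>0}$ converge to those of $(Z(u),\int_0^uZ(s)\,ds)_{u>0}$.
\end{lemma}

\begin{proof}
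Give each run $[x+1,x+R]$ with $x\ge0$ the point $(x/n,\cL-r)$. We claim that these points converge in law, on every window $(0,u]\times(z,\infty)$ with $\mu_\phi(\{z\})=0$, to the Poisson process defining $Z$. A given interval of length $R$ is a run with probability $(1-p)^2p^{R-r}/n$. Given this, $\cL$ has the law of $R-1+A+A'$. So the intensities converge. Only runs with $R\ge r-C(z)$ matter, and with probability tending to one none is longer than $2r$. Killing the walks in $\rho$ and $\rho'$ at distance $r^2$ changes $\cL$ by $O(r^{-2})$, and leaves a dependence range $O(r^2)$. Distinct runs are disjoint, so two given sites both start such a run with probability $O(n^{-2})$. The Chen--Stein theorem for locally dependent indicators \cite[Theorem 2]{AGG} bounds the total variation error of the joint Poisson approximation by a constant times the sum, over dependent pairs, of their joint probabilities and of the products of their probabilities. Applied to any finite partition of the window, this bound is $O(r^2/n)$, which proves the claim.

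Fix $u>0$. With probability tending to one, the longest run in $[0,un]$ has length in $[0.95r,2r]$. By a first moment bound, with probability $1-O(r^4n^{-1/3})$ every run that meets $[0,un]$ and is longer than $2r/3$ is at distance more than $r^3$ from $0$, from $un$ and from every other run longer than $2r/3$. On these events consider a subinterval of $[0,un]$ with at most $r^2$ sites. Either it lies in a window $W\subset[0,un]$ as in Lemma \ref{lem:run}(b), or its principal eigenvalue is at most $\Lambda(0.9r+C_2)$. Let $\cL_u$ be the largest effective length in $[0,un]$, so that $\cL_u-r$ is tight. By Lemmas \ref{lem:loc}(a) and \ref{lem:run}, in probability,
\[
\es-\lambda_{\lfloor un\rfloor}=\frac{\pi^2}{2(\cL_u+o(1))^2}+O(r^{-4})=\frac{\pi^2}{2r^2}-\frac{\pi^2}{r^3}(\cL_u-r+o(1)).
\]
With \eqref{eq:Taylor} this gives $Z_n(u)=\cL_u-r+o(1)$. So $Z_n\to Z$ in finite-dimensional distributions. By monotonicity, the integrals over compact subintervals of $(0,\infty)$ converge jointly.

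It remains to show that $\int_0^\eps Z_n$ tends to zero in probability when $n\to\infty$ and then $\eps\to0$. From above it is bounded by $\eps Z_n(1)$. For the lower bound let $R_x$ be the largest number of consecutive high sites in $[0,x]$. It has mean $\log x/\log(1/p)+O(1)$ and bounded variance \cite{GSW}. Hence $\EE(r-R_x)^+\le C(1+\log(n/x))$ for $1\le x\le n$, and with probability tending to one $R_x\ge r/2$ for all $x\ge n^{3/4}$. For such $x$, the bound $\lambda_x\ge\Lambda(R_x+1)$ and \eqref{eq:Taylor} give
\[
Z_n(x/n)\ge-C\big(1+(r-R_x)^+\big).
\]
The right side contributes $O(\eps\log(1/\eps))$ in mean to $\int_0^\eps$. The range $x\le n^{3/4}$ is negligible since $|Z_n|\le Cr^3$.
\end{proof}

We now prove Theorem \ref{th:Limit}; all error terms are in probability. Note that $\pi^2\beta v_0n=Kt$. Integrating \eqref{eq:Zn} gives
\[
v_0\big(S(un)-ut\big)=\frac{uKt}{2r^2}-\frac{Kt}{r^3}\int_0^uZ_n(s)\,ds.
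\]
The right side is $O(t/r^2)$, and the slope of $S$ on $[un/2,un]$ is $1/v_0+O(r^{-2})$. Theorem \ref{th:Main} therefore yields
\[
M_{ut}=un-v_0\big(S(un)-ut\big)+O(t/r^4)=ua_t+\frac{Kt}{r^3}\Big(\int_0^uZ_n(s)\,ds+o(1)\Big).
\]

Since $Z_n$ is monotone and $Z$ is a.s.\ constant near $u$, we have $Z_n(x/n)=Z_n(u)+o(1)$ uniformly for $|x/n-u|\le1/r$. On this range \eqref{eq:Zn} gives
\[
\oS(x)=x\Big(\frac1{v_0}+\frac{\pi^2\beta}{2r^2}-\frac{\pi^2\beta}{r^3}Z_n(u)\Big)+o(t/r^3).
\]
For $x/n>u+1/r$ we have $\oS(x)\ge x/v_0>ut+t/r$. So the two bounds of Proposition \ref{prop:PAM} agree up to $o(t/r^3)$, and
\[
\om(ut)=ua_t+\frac{Kt}{r^3}\big(uZ_n(u)+o(1)\big).
\]
Lemma \ref{lem:Z} completes the proof.\qed

\medskip
When $\es$ is not isolated in the support, Theorem \ref{th:Main} and Proposition \ref{prop:PAM} reduce the limit law to the extreme value theory of $\lambda_n$, which we have not worked out. We also do not know whether the same transition occurs on $\Z^d$ for $d\ge2$.

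\end{document}
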